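# Optimal Short Cycle Removal without 3-SUM

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abboud, Bringmann and Fischer, and independently Jin and Xu (STOC '23), reduced 3-SUM to All-Edges Triangle in $\Theta(\sqrt n)$-regular graphs with only $O(n^{k/2})$ cycles of each length $k$. The best lower bounds for distance oracles and 4-cycle listing rest on this reduction, and they lost their support when Alman and Vassilevska Williams refuted the 3-SUM conjecture in 2026. The earlier technique of Abboud, Bringmann, Khoury and Zamir (STOC '22) starts from arbitrary graphs of degree $\sqrt n$, where no truly subquadratic algorithm is known. However, it leaves $n^{k/2+\gamma}$ cycles with $\gamma\ge 1/4$.

We obtain $\gamma=0$ from arbitrary graphs. Finding triangles in graphs of degree $\sqrt n$ is subquadratically *equivalent* to its special case with at most $n^{k/2}$ closed $k$-walks for all $k\ge3$, both in the all-edges and in the detection version. If the respective version needs quadratic time, we get:

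- *Distance oracles:* Stretch $k\ge2$ with query time $m^{o(1)}$ needs preprocessing time $m^{1+1/k-o(1)}$. For even $k\ge4$ it needs $m^{1+2/(2k-1)-o(1)}$, which exceeds the bound once derived from 3-SUM.
- *4-cycles:* The $\widetilde O(\min(n^2,m^{4/3})+t)$ algorithms for listing $t$ 4-cycles are optimal. Detecting one 4-cycle needs time $m^{5/4-o(1)}$, up from $m^{7/6-o(1)}$ (which assumed $\omega=2$).

The proof rests on a dichotomy governed by the number of closed 5-walks.

## 1 Introduction

A distance oracle with stretch $\alpha$ preprocesses a graph and then estimates any requested distance within a factor $\alpha$. For graphs with $n$ vertices and $m$ edges, Thorup and Zwick [TZ05] obtain stretch $2k-1$ with preprocessing time $O(kmn^{1/k})$ and query time $O(k)$.

The main evidence that such a polynomial overhead is necessary comes from *short cycle removal*, introduced by Abboud, Bringmann, Khoury and Zamir [ABKZ22]. An oracle can recognize the edges of a graph that lie in triangles, provided that few other edges lie in short cycles. The task is therefore to construct hard triangle instances with few short cycles. Abboud, Bringmann and Fischer [ABF23] and Jin and Xu [JX23] constructed optimal ones from 3-SUM. Chan and Xu [CX24] did so from Exact Triangle, and thus from APSP.

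Alman and Vassilevska Williams [AV26] have since refuted all three of these hypotheses. Their algorithm gives no faster oracle, but it leaves the lower bounds without a foundation. This raises the following question.

> *Can short cycles be removed optimally from an arbitrary graph, with no additive structure behind it?*

### 1.1 This Work: Optimal Short Cycle Removal in Graphs

**The Starting Point.** In *All-Edges Triangle* we are given a tripartite graph with parts $X,Y,Z$. The edges between $Y$ and $Z$ are the *query edges*, and we must find those that lie in a triangle. In *Triangle Detection* we only decide whether a triangle exists. The following assumptions are the ones used in [ABKZ22].

**Hypothesis (Sparse Triangles).** *The* all-edges hypothesis *states that for no $\varepsilon>0$ can All-Edges Triangle be solved in time $O(n^{2-\varepsilon})$ on $n$-vertex graphs of maximum degree at most $\sqrt n$. The stronger* detection hypothesis *states the same for Triangle Detection.*

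To our knowledge both are open. The algorithm of [AV26] needs one part to be much smaller than the others, and the known speedups in the balanced case are subpolynomial [PW26]. Even if the matrix multiplication exponent is $\omega=2$, the algorithm of [AYZ97] takes quadratic time here.

**Short Cycle Removal.** A graph of degree $\sqrt n$ can have about $n^{k/2+1/2}$ cycles of length $k$, whereas a random one has about $n^{k/2}$. The self-reduction of [ABKZ22] reaches $n^{k/2+\gamma}$ for any $\gamma>(\omega-1)/4$, by finding dense pieces and solving them with matrix multiplication. As discussed in [ABF23], reaching $\gamma=0$ along this route appeared to require an open combinatorial conjecture, an algorithmic version of it, and $\omega=2$. We need none of these.

**Theorem 1.1 (Optimal Short Cycle Removal in Graphs).** *Let $0<\varepsilon\le1/2$. Suppose that All-Edges Triangle can be solved in time $O(n^{2-\varepsilon})$ on $n$-vertex graphs that have all degrees in $[\sqrt n/4,\sqrt n]$ and at most $n^{k/2}$ closed $k$-walks for every $k\ge3$. Then it can be solved in time $O(n^{2-\varepsilon/250})$ on all $n$-vertex graphs of maximum degree at most $\sqrt n$. The same holds with Triangle Detection in place of All-Edges Triangle.*

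The theorem is unconditional, and its converse is trivial. For even $k$ the bound $n^{k/2}$ is optimal up to a constant, since the largest eigenvalue is at least the minimum degree. As 3-SUM and APSP reduce to the unrestricted problem (see [ABKZ22, Theorem 4.1]), Theorem 1.1 implies the main theorem of [ABF23]. It strengthens that theorem in two ways: it starts from a problem that remains unbroken, and it also applies to detection.

### 1.2 New Lower Bounds for Distance Oracles

**Theorem 1.2 (Hardness of Distance Oracles).** *Let $k\ge2$ be an integer and $p,q\ge0$. Under the all-edges hypothesis none of the following exists, even for sparse unweighted graphs.*

1. *An oracle with stretch $\alpha<k+1$, preprocessing time $\widetilde O(m^{1+p})$ and query time $\widetilde O(m^q)$, where $kp+(k+1)q<1$.*
2. *A fully dynamic oracle with stretch $2k-1$, update time $\widetilde O(m^p)$ and query time $\widetilde O(m^q)$, where $kp+(k+1)q<1$.*
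3. *For even $k\ge4$ and $k\le\alpha<k+1$: an oracle with stretch $\alpha$, preprocessing time $\widetilde O(m^{1+p})$ and query time $m^{o(1)}$, where $p<2/(\alpha+k-1)$.*

Items 1 and 2 restore the trade-offs of [ABF23], and item 3 goes beyond them. For stretch 4, for example, the exponent rises from $5/4$ to $9/7$.

Two gaps remain. For large stretch, the factor 2 between our bounds and [TZ05] persists. For stretch $2\le\alpha<3$ we get only the exponent $3/2$. The exponent $1+2/(1+\alpha)$ of [ABF23] uses denser triangle instances, and we do not recover it.

### 1.3 New Lower Bounds for 4-Cycles

**Theorem 1.3 (Hardness of Listing 4-Cycles).** *Under the all-edges hypothesis, for no $\varepsilon>0$ can the $t$ 4-cycles of a graph be listed in time $\widetilde O(n^{2-\varepsilon}+t)$ or $\widetilde O(m^{4/3-\varepsilon}+t)$.*

This matches the known algorithms [AKLS22, JX23]. The next theorem uses the detection part of Theorem 1.1, which the reductions from 3-SUM do not provide.

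**Theorem 1.4 (Hardness of Detecting 4-Cycles).** *Under the detection hypothesis, for no $\varepsilon>0$ can any of the following be done in time $O(m^{5/4-\varepsilon})$ or $O(m+n^{5/3-\varepsilon})$: detecting a 4-cycle, detecting a triangle in a 4-cycle-free graph, or approximating the girth within a factor below $5/3$.*

The table compares the exponents of $m$. The oracle rows refer to preprocessing time, for stretch $k\ge3$ and query time $m^{o(1)}$. The entries for [ABKZ22] assume $\omega=2$ and are smaller otherwise.

| Problem | From sparse triangles [ABKZ22] | From 3-SUM, now refuted [ABF23] | From sparse triangles, this work |
|---|---|---|---|
| Oracle, odd $k$ | $1+\frac1{4k+2}$ | $1+\frac1k$ | $1+\frac1k$ |
| Oracle, even $k$ | $1+\frac1{4k+2}$ | $1+\frac1k$ | $1+\frac2{2k-1}$ |
| 4-cycle listing | $5/4$ | $4/3$ | $4/3$ |
| 4-cycle detection | $7/6$ | none | $5/4$ |

### 1.4 Relation to Earlier Techniques

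Random slicing, dense pieces between two adjacent neighborhoods, and their treatment by matrix multiplication come from [ABKZ22]. So does the plan of deleting all 4-cycles from slices. Bounding longer cycles by 4-cycles through the spectrum is due to [JX23]. Our clusters are in the spirit of Arora, Barak and Steurer [ABS10], who find small non-expanding sets in graphs with many large eigenvalues.

The reductions behind Theorem 1.3 and items 1 and 2 of Theorem 1.2 are essentially those of [ABF23, JX23], and we include them for completeness. Item 3 extends the butterfly construction of [PRT12, ABF23] past stretch 3. The main new ingredients are the 5-walk dichotomy (Lemmas 4.3 and 5.2) and the lossless treatment of clusters (Lemma 5.3).

### 1.5 Outline

Section 2 fixes notation and Section 3 sketches the proof. Section 4 develops three subroutines, and Section 5 proves Theorem 1.1. Sections 6 and 7 treat 4-cycles and distance oracles.

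## 2 Preliminaries

Graphs are simple, undirected and unweighted, and $N(v)$ is the neighborhood of $v$. The notation $\widetilde O$ hides polylogarithmic factors, which also pay for sorting and adjacency tests.

**Randomness.** Our instances have a size parameter $d$. "With high probability" means with probability $1-d^{-c}$ for any desired constant $c$, and $C$ denotes a sufficiently large constant. We amplify assumed algorithms to this level by repetition. Expected running times become worst-case ones by aborting and restarting $O(\log d)$ times.

**Triangle Instances.** An arbitrary graph becomes tripartite by taking three copies of its vertex set. So an instance of either hypothesis can be viewed as a tripartite graph with at most $d^2$ vertices and maximum degree at most $d$, where $d=\Theta(\sqrt n)$ is a power of two. Quadratic time then means $d^4$. Note that each triangle has exactly one query edge.

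**Closed Walks.** For a graph $H$ with adjacency matrix $A$, let $W_k(H)=\operatorname{tr}(A^k)$ be the number of closed $k$-walks, and let $W_4(v)=(A^4)_{vv}$. Deleting vertices or edges never increases these numbers.

**Lemma 2.1 (Closed Walks).** *Let $H$ have at most $N$ vertices and maximum degree at most $\Delta$.*

1. *$W_k\le W_4^{k/4}$ for $k\ge4$, and $W_5\le W_4^{5/6}W_{10}^{1/6}$.*
2. *If $W_4(v)\le\tau$ for all $v$, then all entries of $A^4$ are at most $\tau$, and all entries of $A^5$ are at most $\Delta\tau$.*
3. *At most $2N\Delta^2$ closed 4-walks fail to trace a 4-cycle.*

*Proof.* We have $W_k\le\sum_i|\lambda_i|^k$ for the eigenvalues $\lambda_i$, with equality for even $k$. Item 1 follows from monotonicity of $\ell_p$-norms and from Hölder's inequality, as $5=\frac56\cdot4+\frac16\cdot10$. For item 2, the matrix $A^4$ is positive semidefinite, so its largest entry is on the diagonal, and $A^5=A\cdot A^4$. For item 3, such a walk repeats a vertex at two opposite positions. ∎

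**Definition 2.2 (Tame Graph).** A tripartite graph is *$d$-tame* if it has at most $d^2$ vertices, maximum degree at most $d$, $W_3\le d^3$ and $W_4\le d^4$.

By Lemma 2.1, a $d$-tame graph satisfies $W_k\le d^k$ for every $k\ge3$.

**Slices.** Assign each vertex independently and uniformly to one of several *groups* within its part. A *slice* is the subgraph induced by one group from each part. Each triangle lies in exactly one slice. After bucketing the edges by their pair of groups, we can write down each slice in time linear in its size.

In *$(u,r)$-slicing*, $X$ has $\lceil d/u\rceil$ groups, and $Y$ and $Z$ have $\lceil d/r\rceil$ groups each. Chernoff's bound gives the following.

**Lemma 2.3 (Size of Slices).** *Let $d^{\Omega(1)}\le u,r\le d$. The $(u,r)$-slicing of a $d$-tame graph has $O(d^3/(ur^2))$ slices. With high probability, every $X$-group has $O(du)$ vertices and contains $O(u)$ neighbors of any vertex. Likewise, every other group has $O(dr)$ vertices and contains $O(r)$ neighbors of any vertex.*

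## 3 Technical Overview

Suppose that the input has $W_4\approx Kd^4$. We want to halve the excess $K$ repeatedly, by dealing with the triangles through certain edges and then deleting those edges. Let $L$ be a tiny power of $d$, the factor that we intend to save.

**Warm-Up: Disjoint Dense Pieces.** Consider $K$ disjoint random graphs of degree $d$, each on $d^2/K$ vertices. For small $K$, matrix multiplication is too slow unless $\omega=2$. But we do not have to solve these pieces ourselves. Slice each with $K$ groups per part. This gives $K^4$ random-like graphs with about $r^2$ vertices and degree about $r$, where $r=d/K$. Their total brute-force cost is $K^4r^4=d^4$, so any polynomial saving on tame graphs carries over.

**Few Closed 5-Walks: List the Triangles.** A general graph need not split into such pieces. Most of its closed 4-walks, however, pass through edges that lie on $\Omega(Kd)$ of them. Sample edges $ab$ at rate about $1/(Kd)$. Then each such heavy edge runs between $N(a)$ and $N(b)$ for some sample. To find the triangles through these edges, we enumerate the 2-paths from $N(a)$ to $N(b)$. Each of them closes a 5-walk with $ab$, so the total cost is about $W_5/(Kd)$. This is subquadratic if $W_5\le Kd^5/L$.

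**Many Closed 5-Walks: Find the Pieces.** Otherwise $W_5$ is nearly as large as the trivial bound $dW_4$. Then a substantial share of the fourth moment comes from eigenvalues of magnitude close to $d$, as in the warm-up. We recover the pieces as the sets of large entries in random rows of $A^4$ and $A^5$. These *clusters* may overlap, and triangles may leave them, but both effects cost only a factor $L^{O(1)}$. Once the edges inside the clusters are gone, we are back in the first case.

If $K$ is close to $d$, the slices would be too small to give a polynomial saving. In that range ordinary fast matrix multiplication suffices.

## 4 Tools for Deleting Vertices and Edges

Throughout, we *mark* a query edge when we learn that it lies in a triangle. Listing a triangle includes marking its query edge. All graphs in this section have size polynomial in $d$.

**Lemma 4.1 (Trimming).** *Let $H$ have at most $N$ vertices and maximum degree at most $\Delta$, and let $\tau>0$. With high probability, in time*
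$$\widetilde O\big(N\Delta+N\Delta^3/\tau+\Delta^2W_4(H)/\tau\big)$$
*we can find a vertex set $U$ and list all triangles meeting $U$, such that $W_4(v)\le\tau$ for every vertex of $H-U$.*

*Proof.* A *trial* at $v$ takes three steps. Each step chooses a uniform index in $\{1,\dots,\Delta\}$ and moves to the neighbor with that index, failing if there is none. The trial succeeds if it ends in $N(v)$, which has probability $W_4(v)/\Delta^3$.

Run $\lceil C(\Delta^3/\tau)\log d\rceil$ trials at each $v$, and put $v$ in $U$ if the success rate is at least $\frac34\tau/\Delta^3$. By Chernoff's bound, $U$ contains all vertices with $W_4(v)>\tau$ and none with $W_4(v)<\tau/2$. Hence $|U|\le2W_4(H)/\tau$. For each vertex of $U$, test all pairs of its neighbors. ∎

**Lemma 4.2 (Closure).** *Let $H$ have maximum degree at most $d$, let $S\subseteq V(H)$, and let $1\le\theta\le d$. Let $S^+$ consist of $S$ and all vertices with at least $d/\theta$ neighbors in $S$. Then $|S^+|\le(1+\theta)|S|$. In time $\widetilde O(|S|d^2/\theta)$ we can compute $S^+$ and list all triangles with two vertices in $S$ and one outside $S^+$.*

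*Proof.* Scanning the edges at $S$ produces all nonempty lists $N(c)\cap S$. Their total length is at most $|S|d$, which gives the size bound. For $c\notin S^+$, test all pairs in the list of $c$. Since such a list is shorter than $d/\theta$, there are at most $|S|d\cdot d/\theta$ tests. ∎

For the third tool, fix $1\le K\le d$. Declare each ordered edge $(a,b)$ a *seed* independently with probability $\pi=\min(1,C\log d/(Kd))$. An edge $vw$ is *covered* if $v\in N(a)$ and $w\in N(b)$ for some seed $(a,b)$.

**Lemma 4.3 (Covered Edges).** *Let $H$ have at most $d^2$ vertices and maximum degree at most $d$.*

1. *The covered edges can be found in expected time $\widetilde O(d^4/K)$. With high probability, deleting them leaves a graph with $W_4\le Kd^4/2$.*
2. *All triangles with a covered edge can be listed in expected time $\widetilde O\big(d^4/K+W_5(H)/(Kd)\big)$.*
3. *Alternatively, their query edges can be marked in expected time $\widetilde O(d^{4.7}/K)$.*

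*Proof.* Let $B$ be the adjacency matrix. There are at most $d^3$ ordered edges, so the expected number of seeds is $\widetilde O(d^2/K)$.

(1) Each seed covers at most $d^2$ edges, which we find by brute force. For an edge $vw$, exactly $(B^3)_{vw}$ ordered edges $(a,b)$ satisfy $v\in N(a)$ and $w\in N(b)$. So with high probability every edge with $(B^3)_{vw}\ge Kd/2$ is covered. The remaining graph then has
$$W_4\le\sum_{(v,w)\text{ uncovered edge}}(B^3)_{vw}\le d^3\cdot Kd/2.$$

(2) For a seed $(a,b)$, enumerate the 2-walks from $a$ and from $b$. In time $\widetilde O(d^2)$ this yields all nonempty lists $N(a)\cap N(c)$ and $N(b)\cap N(c)$. For each $c$, test every $v$ in the first list against every $w$ in the second. This finds every triangle $vwc$ whose edge $vw$ is covered by $(a,b)$. The number of tests is
$$\sum_c(B^2)_{ac}(B^2)_{cb}=(B^4)_{ab}.$$
Summing $(B^4)_{ab}$ over all ordered edges gives $W_5(H)$. So the expected number of tests is $\pi W_5(H)$.

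(3) For a seed $(a,b)$, apply Lemma 4.2 with $S=N(a)\cup N(b)$ and $\theta=d^{0.3}$. This takes time $\widetilde O(d^{2.7})$. Cut $S^+$ into $O(d^{0.3})$ blocks $T$ of size at most $d$. Each remaining triangle with two vertices in $S$ lies in some $H[S\cup T]$. Solve each of these graphs by squaring its adjacency matrix in time $O(d^{2.4})$ [CW90]. The cost per seed is $\widetilde O(d^{2.7})$. ∎

## 5 Decomposition into Tame Graphs

This section proves the following statement and derives Theorem 1.1 from it.

**Theorem 5.1 (Decomposition).** *Fix $0<\delta\le1/120$ and let $L=d^\delta$. Let $G$ be tripartite, with at most $d^2$ vertices and maximum degree at most $d$. In expected time $\widetilde O(d^4/L)$ we can mark some query edges and output subgraphs $G_1,\dots,G_s$ with numbers $D_i\ge d^{1/4}$, such that with high probability:*

1. *A query edge lies in a triangle of $G$ if and only if it is marked or lies in a triangle of some $G_i$.*
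2. *Each $G_i$ is $D_i$-tame.*
3. *$\sum_iD_i^4\le\widetilde O(L^{60}d^4)$.*

We may assume that $d$ is a large power of two. Call a triangle *settled* if its query edge is marked or if it is contained in an output graph. In Sections 5.1 and 5.2, $K$ is a power of two with $L<K\le d^{3/4}$.

### 5.1 Clusters

Let $H\subseteq G$ have adjacency matrix $A$. The *cluster* of a vertex $c$ is
$$S_c=\big\{v:\ (A^4)_{cv}\ge Kd^2/L^6\ \text{ or }\ (A^5)_{cv}\ge Kd^3/L^6\big\}.$$
Rows of $A^j$ sum to at most $d^j$, so $|S_c|\le2L^6d^2/K$. Five matrix-vector products compute $S_c$ in time $O(d^3)$.

**Lemma 5.2 (Few Closed 5-Walks).** *Suppose that $W_4(v)\le LKd^2$ for all vertices of $H$, and that $W_4(H)\le Kd^4$. Sample $\lceil CKL^8\log d\rceil$ uniform centers $c$, and delete every edge with both endpoints in one sampled cluster. With high probability, the remaining graph $H'$ has $W_5(H')\le2Kd^5/L$.*

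*Proof.* If an edge lies inside $S_c$ for at least $d^2/(KL^8)$ vertices $c$, each sample deletes it with probability at least $1/(KL^8)$. So with high probability every edge $vw$ of $H'$ lies inside fewer than $d^2/(KL^8)$ clusters. For such an edge, split
$$(A^9)_{vw}=\sum_c(A^4)_{vc}(A^5)_{cw}$$
into three kinds of terms.

- Terms with $v\notin S_c$ contribute at most $(Kd^2/L^6)\sum_c(A^5)_{cw}\le Kd^7/L^6$.
- Terms with $w\notin S_c$ contribute at most $(Kd^3/L^6)\sum_c(A^4)_{vc}\le Kd^7/L^6$.
- Fewer than $d^2/(KL^8)$ terms remain. By Lemma 2.1(2) each is at most $LKd^2\cdot LKd^3$, so they also contribute at most $Kd^7/L^6$.

Thus every ordered edge of $H'$ starts at most $3Kd^7/L^6$ closed 10-walks, and $W_{10}(H')\le3Kd^{10}/L^6$. By Lemma 2.1(1),
$$W_5(H')\le(Kd^4)^{5/6}\,(3Kd^{10}/L^6)^{1/6}\le2Kd^5/L.\qquad∎$$

### 5.2 Slicing a Cluster

Put $r=d/K$, and note that $r\ge d^{1/4}\ge L^{30}$.

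**Lemma 5.3 (Clusters Have Tame Slices).** *Let $F\subseteq G$ have at most $4L^{21}d^2/K$ vertices, each with $W_4(v)\le LKd^2$. Suppose that each query edge lies in at most $L$ triangles of $F$. In expected time $\widetilde O(K^3r^4/L^9)$ we can settle all triangles of $F$, outputting $K^3$ subgraphs. With high probability, all of them are $4L^{13}r$-tame.*

*Proof.* Slice $F$ with $K$ groups per part. Each vertex belongs to a given slice independently with probability $1/K$. So with high probability every slice has at most $N=8L^{21}r^2$ vertices and maximum degree at most $\Delta=2r$.

We have $W_4(F)\le4L^{22}d^4$, and a 4-cycle belongs to a given slice with probability $K^{-4}$. By Lemma 2.1(3), the expected value of $W_4$ in a slice is therefore
$$O(L^{22}r^4+N\Delta^2)=O(L^{22}r^4).$$

Trim each slice by Lemma 4.1 with $\tau=L^{31}r^2$, and output what is left. This settles every triangle of $F$. Including its construction, a slice costs expected time
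$$\widetilde O\big(L^{21}r^3+r^2\cdot L^{22}r^4/\tau\big)=\widetilde O(r^4/L^9),$$
where we used $r\ge L^{30}$.

A trimmed slice has $W_4\le N\tau=8L^{52}r^4$. It has at most $8L^{21}r^3$ edges, so $W_3\le48L^{22}r^3$. For $D=4L^{13}r$, the four quantities $N,\Delta,W_3,W_4$ are thus at most $D^2,D,D^3,D^4$, respectively. ∎

### 5.3 The Algorithm

**Algorithm 1.** The current graph $H$ is initially $G$.

1. For each query edge $yz$, test $\lceil C(d/L)\log d\rceil$ random neighbors of $y$ for adjacency to $z$. If a triangle is found, mark $yz$ and delete it.
2. For $K=d,d/2,d/4,\dots$, as long as $K>L$, run the following *phase*.
   - If $K>d^{3/4}$:
     - (a) Sample seeds, apply Lemma 4.3(3), and delete the covered edges.
   - Otherwise:
     - (b) Trim $H$ by Lemma 4.1 with $\tau=LKd^2$.
     - (c) Sample centers as in Lemma 5.2. For each center $c$, apply Lemma 4.2 to $S_c$ with $\theta=L^{15}$, and then apply Lemma 5.3 to a copy of $H[S_c^+]$. After all centers are processed, delete the edges inside the sampled clusters.
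     - (d) Sample seeds, apply Lemma 4.3(2), and delete the covered edges.
3. Output $H$, with $D=2Ld$.

Phase $K$ starts with $W_4(H)\le Kd^4$. For $K=d$ this is the trivial bound $d^2\cdot d^3$, and Lemma 4.3(1) maintains it from one phase to the next. Also, with high probability, after Step 1 each query edge lies in at most $L$ triangles of $H$.

The lemmas invoked in Step (c) are therefore applicable. Step (b) supplies the bound on $W_4(v)$, and
$$|S_c^+|\le(1+L^{15})\cdot2L^6d^2/K\le4L^{21}d^2/K.$$

**Lemma 5.4 (Correctness of Algorithm 1).** *With high probability, items 1–3 of Theorem 5.1 hold, and all $D_i\ge d^{1/4}$.*

*Proof.* Only edges in triangles are marked. We claim that a triangle is settled before any of its vertices or edges is deleted from $H$. In Step 1, the deleted edge is the triangle's own query edge and is marked. In Steps (a), (b) and (d), the claim is part of Lemmas 4.1 and 4.3. In Step (c), a triangle with an edge inside $S_c$ is either listed by Lemma 4.2, or lies in $H[S_c^+]$ and is settled by Lemma 5.3. Step 3 settles all surviving triangles. This proves item 1.

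The graph in Step 3 has $W_4\le Ld^4$ and $W_3\le3Ld^3$, so it is $2Ld$-tame. All other output graphs are tame by Lemma 5.3, with $D_i=4L^{13}r\ge d^{1/4}$. This proves item 2.

Each of the $O(\log d)$ phases adds at most
$$\widetilde O(KL^8)\cdot K^3\cdot(4L^{13}d/K)^4=\widetilde O(L^{60}d^4)$$
to $\sum_iD_i^4$, and Step 3 adds $16L^4d^4$. This proves item 3. ∎

**Lemma 5.5 (Running Time of Algorithm 1).** *The expected running time is $\widetilde O(d^4/L)$.*

*Proof.* Step 1 takes time $\widetilde O(d^3\cdot d/L)$. It remains to bound a single phase.

Step (a) takes time $\widetilde O(d^{4.7}/K)\le\widetilde O(d^{3.95})$. Step (b) takes time $\widetilde O(d^3+d^2\cdot Kd^4/\tau)=\widetilde O(d^4/L)$.

In Step (c) there are $\widetilde O(KL^8)$ centers. Computing the cluster, applying Lemma 4.2 and applying Lemma 5.3 together cost
$$\widetilde O\Big(d^3+\frac{L^6d^2}{K}\cdot\frac{d^2}{L^{15}}+\frac{K^3r^4}{L^9}\Big)=\widetilde O\Big(\frac{d^4}{KL^9}\Big)$$
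per center, as $KL^9\le d$. The total is $\widetilde O(d^4/L)$.

When Step (d) begins, Lemma 5.2 gives $W_5(H)\le2Kd^5/L$. So this step takes time $\widetilde O(d^4/K+d^4/L)$, and $K>L$.

The low-probability failures contribute negligibly, since the worst-case time is polynomial. ∎

Lemmas 5.4 and 5.5 prove Theorem 5.1.

### 5.4 Putting the Pieces Together

**Corollary 5.6 (Hardness of Tame Graphs).** *Let $0<\eta\le1$. If All-Edges Triangle can be solved in expected time $\widetilde O(d^{4-\eta})$ on $d$-tame graphs, then it can be solved in time $\widetilde O(n^{2-\eta/488})$ on all graphs of maximum degree at most $\sqrt n$. The same holds for Triangle Detection.*

*Proof.* Apply Theorem 5.1 with $\delta=\eta/244$ and solve each $G_i$. For detection, answer "yes" if an edge is marked or some $G_i$ has a triangle. Since $D_i\ge d^{1/4}$,
$$\sum_iD_i^{4-\eta}\le d^{-\eta/4}\sum_iD_i^4\le\widetilde O(L^{60}d^{4-\eta/4})=\widetilde O(d^4/L).$$
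Finally, $d^4/L=O(n^{2-\eta/488})$. ∎

*Proof of Theorem 1.1.* We pad a $d$-tame graph to make it nearly regular. Pick a prime $P\in[d,2d]$. Fill each part up to $P^2$ vertices with isolated vertices, and identify it with the plane $\mathbb F_P^2$. For each part, add $P^2$ new vertices representing the non-vertical lines, and join each line to its points. Place the lines of $X$ in $Y$, those of $Y$ in $Z$, and those of $Z$ in $X$.

The neighbors of a line form an independent set, so no triangle is created. The new edges form a $P$-regular 4-cycle-free graph on $6P^2$ vertices, which has $W_4\le12P^4$ by Lemma 2.1(3). Since $W_4^{1/4}$ is the Schatten 4-norm of the adjacency matrix, the triangle inequality shows that the union has
$$W_4\le(1+12^{1/4})^4P^4<68P^4.$$

Now take two disjoint copies of the union. The result has $n'=12P^2$ vertices and degrees in $[P,2P]\subseteq[\sqrt{n'}/4,\sqrt{n'}]$. It satisfies $W_3\le2d^3\le(n')^{3/2}$ and $W_4\le136P^4\le(n')^2$. By Lemma 2.1, $W_k\le(n')^{k/2}$ for all $k\ge3$.

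The construction takes time $O(d^3)$. So the assumed algorithm solves $d$-tame graphs in time $O(d^{4-2\varepsilon})$, and Corollary 5.6 with $\eta=2\varepsilon$ finishes the proof. ∎

## 6 Hardness of 4-Cycle Listing and Detection

By Corollary 5.6, it suffices from now on to solve a $d$-tame graph $G$ in expected time $d^{4-\Omega(1)}$. In this section we may assume $\varepsilon\le1/4$. We use $(r,r)$-slicing, with $s=\lceil d/r\rceil$ groups per part. A 4-cycle lies in a given slice with probability $s^{-4}$. Hence the expected number of *incidences*, that is, pairs of a slice and a 4-cycle in it, is at most $d^4/s$.

For a tripartite graph $H$, define $H^*$ by replacing each $x\in X$ with an edge $x'x''$. The vertex $x'$ inherits the neighbors of $x$ in $Y$, and $x''$ inherits those in $Z$.

**Lemma 6.1 (Triangles Become 4-Cycles).** *The 4-cycles of $H^*$ that use an edge $x'x''$ correspond bijectively to the triangles of $H$. The other 4-cycles of $H^*$ map injectively to 4-cycles of $H$.*

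*Proof.* A 4-cycle through $x'x''$ has the form $x''x'yz$, which says exactly that $xyz$ is a triangle. Any other 4-cycle contains at most one of $x',x''$ for each $x$, because these two have no common neighbor. Contracting the new edges therefore keeps it a 4-cycle, and distinct cycles stay distinct. ∎

*Proof of Theorem 1.3.* Take $r=d^{1-\varepsilon/2}$ and list the 4-cycles of $H^*$ for every slice $H$. This reveals all triangles of $G$. Each $H^*$ has $O(d^2)$ vertices and $O(d^3)$ edges, so either assumed algorithm takes time $\widetilde O(d^{4-2\varepsilon})$ plus its output size. By Lemma 6.1, the expected total time is
$$\widetilde O(s^3d^{4-2\varepsilon}+d^3+d^4/s)=\widetilde O(d^{4-\varepsilon/2}).\qquad∎$$

For detection we have to find the 4-cycles of the slices ourselves.

**Lemma 6.2 (Listing Incidences).** *For $d^{\Omega(1)}\le r\le d$, all incidences can be listed in expected time $\widetilde O(d^4/s)$.*

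*Proof.* Enumerate all 2-paths of $G$ whose endpoints $v\ne v'$ lie in a common group. By Lemma 2.3 there are $O(d^2\cdot s\cdot r^2)=O(d^4/s)$ of them. By sorting, obtain for each such pair $\{v,v'\}$ the list of its common neighbors, ordered by part and group.

A 4-cycle in a slice has two vertices $v,v'$ in the same part. They are opposite on the cycle and share a group. The other two vertices $w,w'$ either share a group or lie in different parts. Conversely, each such pair $\{w,w'\}$ from the list of $\{v,v'\}$ gives a 4-cycle, which lies in exactly $s$ slices or exactly one slice, respectively.

Enumerate these pairs and their slices. Each incidence appears at most twice, so this takes time linear in the lengths of the lists and the number of incidences. ∎

*Proof of Theorem 1.4.* Take $r=d^{1/2-\varepsilon/2}$. For each incidence, pick an edge of the cycle and test in time $\widetilde O(r)$ whether it lies in a triangle of the slice. If it does, answer "yes". Otherwise delete it from that slice. This takes expected time $\widetilde O(rd^4/s)=\widetilde O(d^{4-\varepsilon})$ and destroys no triangle.

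Every slice $H$ is now 4-cycle-free. It has a triangle if and only if $H^*$ has a 4-cycle, and if it has none, its girth is at least 5. So an algorithm for any of the three problems decides whether $H$ has a triangle.

There are $O(d^3/r^3)$ slices, each with $O(dr)$ vertices and $O(dr^2)$ edges. Their total size is $O(d^4/r)$. Depending on which time bound is assumed, the calls take additional time of order
$$\frac{d^3}{r^3}(dr^2)^{5/4-\varepsilon}=d^{4+\varepsilon/4}(dr^2)^{-\varepsilon}\qquad\text{or}\qquad\frac{d^3}{r^3}(dr)^{5/3-\varepsilon}=d^{4+2\varepsilon/3}(dr)^{-\varepsilon}.$$
Both are at most $d^{4-\varepsilon/3}$. ∎

## 7 Hardness of Distance Oracles

The three reductions share one scheme. Apply $(u,r)$-slicing to a $d$-tame graph. Each of the $O(d^3/(ur^2))$ slices has $O(dur)$ edges at $X$ and $O(dr^2)$ query edges. In every slice, the oracle selects some query edges as *candidates*, including all that lie in a triangle of the slice. We check each candidate $yz$ in time $\widetilde O(u)$ by scanning the neighbors of $y$ in the $X$-group. If a slice has $\kappa$ candidates in expectation, the checks take expected total time $\widetilde O(d^3\kappa/r^2)$.

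Each graph given to an oracle has $O(m)$ vertices and edges for the value $m$ stated below. Adding a disjoint path on $\lceil m\rceil$ vertices makes it sparse.

**Lemma 7.1 (Few Short Cycles).** *For constant $a\ge1$, a slice contains in expectation at most $u^ar^{a+1}$ cycles of length $2a+1$ with exactly one query edge.*

*Proof.* Such a cycle has $a$ vertices in $X$ and $a+1$ in $Y\cup Z$. So it lies in the slice with probability at most $(u/d)^a(r/d)^{a+1}$. The tame graph has at most $d^{2a+1}$ cycles of this length. ∎

### 7.1 Stretch $k$

*Proof of Theorem 1.2(1).* Preprocess each slice without its query edges, so $m=dur$. A query edge $yz$ is a candidate if its estimate is at most $2\alpha$. In that case the distance is even and below $2k+2$, so $yz$ closes a cycle as in Lemma 7.1 with $a\le k$. Thus $\kappa=O(u^kr^{k+1})$. Preprocessing, queries and checks take total time
$$\widetilde O\Big(\frac{d^4m^p}{r}+\frac{d^4m^q}{u}+d^3r^{k-1}u^k\Big).\tag{1}$$

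Choose $p'>p$ and $q'>q$ with $kp'+(k+1)q'<1$. Set $m=d^{1/(1-p'-q')}$, $r=m^{p'}$ and $u=m^{q'}$, so that indeed $m=dur$. Then
$$r^{k-1}u^k=d\cdot m^{kp'+(k+1)q'-1}\le d^{1-\Omega(1)},$$
and in particular $u,r\le d$. All three terms of (1) are $d^{4-\Omega(1)}$. ∎

### 7.2 Dynamic Distance Oracles

*Proof of Theorem 1.2(2).* Use one oracle for each pair of an $X$-group and a $Z$-group. Insert the edges between the two groups, each subdivided into a path of length $k$, and add a hub vertex. Again $m=dur$.

For each $y\in Y$, join the hub to the $O(u)$ neighbors of $y$ in the $X$-group. Query its distance to the $O(r)$ neighbors $z$ of $y$ in the $Z$-group, and then remove the hub edges. Call $yz$ a candidate if the estimate is at most $(2k-1)(k+1)$. An edge in a triangle gives distance $k+1$ and is therefore a candidate.

For any candidate, a shortest path from the hub to $z$ has length $1+(2a-1)k$ for some $a$, and the threshold forces $a\le k$. Replacing the hub by $y$ and adding $yz$ gives a cycle as in Lemma 7.1. So $\kappa=O(u^kr^{k+1})$.

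There are $O(d^2/(ur))$ oracles. Together they perform $O(d^4/r)$ updates and $O(d^4/u)$ queries. The time is again (1), and the same parameters apply. ∎

### 7.3 Even Stretch

Let $k\ge4$ be even, let $k\le\alpha<k+1$, and put $g=(\alpha+k-1)/2$. We assume an oracle with $p<1/g$. Let $h$ be a large constant and $r=\sigma^h$ for an integer $\sigma$.

**The Gadget.** The *butterfly* has vertices $(\ell,i)$ with $\ell\in\{1,\dots,\sigma\}^h$ and $0\le i\le h$. It joins $(\ell,i-1)$ to $(\ell',i)$ whenever $\ell$ and $\ell'$ agree outside position $i$. It has $O(r\sigma)$ edges.

Any vertex of layer $0$ is at distance $h$ from any vertex of layer $h$. Two vertices of layer $0$ are at distance $2b$, where the *depth* $b$ is the last position at which their strings differ, or $0$ if they are equal. The same holds in layer $h$, with positions counted from the other end. In both layers depth is an ultrametric. A uniform string has depth at most $b$ from a fixed one with probability $\sigma^{b-h}$.

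**The Construction.** In each slice, delete the query edges and replace every $x\in X$ by a butterfly. Give each $v\in Y\cup Z$ one uniform string $\ell(v)$, to be used in *all* butterflies. For each edge $xv$, join $v$ to $(\ell(v),0)$ in the butterfly of $x$ if $v\in Y$, and to $(\ell(v),h)$ if $v\in Z$. The resulting graph has size $O(m)$ for $m=dur\sigma$.

An edge in a triangle has endpoints at distance at most $h+2$. So we call a query edge a candidate if its estimate is at most $\alpha(h+2)$.

**Lemma 7.2 (Few Candidates).** *We have $\kappa=O(u^{\alpha(h+2)/2}\,r^{g+1}\sigma^\alpha)$.*

*Proof.* A *hop* is a shortest route between two distinct vertices of $Y\cup Z$ through one given butterfly. It is either a *crossing* between $Y$ and $Z$, of length $h+2$, or a *turn* within one part, of length $2+2b$ where $b$ is the depth.

For a candidate $yz$, take a shortest $y$-$z$ path with the fewest hops. We claim that it uses no butterfly twice. Otherwise, replace the two hops through that butterfly, and everything between them, by a single hop. This does not increase the length:

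- If the new hop is a crossing, the replaced section contained a crossing.
- If it is a turn and the section contained a crossing, then the section contained two. These have length $2h+4$, more than any turn.
- If the section consisted of turns only, the ultrametric inequality applies.

The replacement has fewer hops, which proves the claim.

So the $a$ hops and the edge $yz$ form a cycle as in Lemma 7.1, with $a\le\alpha(h+2)/2$. The number $c$ of crossings is odd and at most $\alpha$, hence $c\le k-1$. The depths of the $a-c$ turns sum to at most $(\alpha-c)(h+2)/2$.

Now fix such a cycle in the slice and expose the strings along it. Each turn ends at a vertex with a fresh string. So prescribed depths $b_1,\dots,b_{a-c}$ occur with probability at most $\prod_i\sigma^{b_i-h}$. There are $O(1)$ depth vectors. The cycle therefore satisfies the bound on the sum of depths with probability
$$O\big(r^{c-a}\sigma^{(\alpha-c)(h+2)/2}\big)\le O\big(r^{(\alpha+c)/2-a}\sigma^\alpha\big)\le O\big(r^{g-a}\sigma^\alpha\big).$$
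Multiply by $u^ar^{a+1}$ and sum over $a$. ∎

*Proof of Theorem 1.2(3).* Preprocessing, queries and checks take total time
$$\widetilde O\Big(\frac{d^4\sigma\,(dur\sigma)^p}{r}+\frac{d^{4+o(1)}}{u}+d^3r^{g-1}\sigma^\alpha u^{\alpha(h+2)/2}\Big).$$
Since $p<1/g$, we can choose $\rho$ with $p/(1-p)<\rho<1/(g-1)$. Note that $\rho<1$. Set $\sigma=\lceil d^{\rho/h}\rceil$, so that $r=\Theta(d^\rho)$, and set $u=d^\eta$.

Without the powers of $\sigma$ and $u$, the first and third terms have exponents $4+p(1+\rho)-\rho$ and $3+\rho(g-1)$. Both are below 4. They remain below 4 with these powers included, if we first choose $h$ large enough and then $\eta>0$ small enough. The second term is $d^{4-\eta+o(1)}$. By Corollary 5.6, the all-edges hypothesis fails. ∎

## References

- [ABF23] A. Abboud, K. Bringmann, N. Fischer. Stronger 3-SUM lower bounds for approximate distance oracles via additive combinatorics. STOC 2023. arXiv:2211.07058.
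- [ABKZ22] A. Abboud, K. Bringmann, S. Khoury, O. Zamir. Hardness of approximation in P via short cycle removal: cycle detection, distance oracles, and beyond. STOC 2022. arXiv:2204.10465.
- [ABS10] S. Arora, B. Barak, D. Steurer. Subexponential algorithms for Unique Games and related problems. FOCS 2010.
- [AKLS22] A. Abboud, S. Khoury, O. Leibowitz, R. Safier. Listing 4-cycles. arXiv:2211.10022.
- [AV26] J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
- [AYZ97] N. Alon, R. Yuster, U. Zwick. Finding and counting given length cycles. Algorithmica, 1997.
- [CW90] D. Coppersmith, S. Winograd. Matrix multiplication via arithmetic progressions. Journal of Symbolic Computation, 1990.
- [CX24] T. M. Chan, Y. Xu. Simpler reductions from Exact Triangle. SOSA 2024. arXiv:2310.11575.
- [JX23] C. Jin, Y. Xu. Removing additive structure in 3SUM-based reductions. STOC 2023. arXiv:2211.07048.
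- [PRT12] M. Pătraşcu, L. Roditty, M. Thorup. A new infinity of distance oracles for sparse graphs. FOCS 2012.
- [PW26] N. Pant, R. Williams. Beating trivial time for tricky triangle tasks. arXiv:2606.27727.
- [TZ05] M. Thorup, U. Zwick. Approximate distance oracles. Journal of the ACM, 2005.
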